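\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introdefi}[introthm]{Definition}
\newtheorem{introquest}[introthm]{Question}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}

\newcommand{\HH}{\operatorname{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\TT}{\mathcal{T}}

\begin{document}

\title[Bounded cohomology of groups of type F]{Bounded cohomology of groups of type~F:\\
vanishing and realisation in dimension two}
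\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{bounded cohomology, boundedly acyclic groups, aspherical complexes, small cancellation, Rips construction}

\begin{abstract}
We construct finite aspherical $2$-complexes whose fundamental groups are non-amenable and boundedly acyclic. To our knowledge, these are the first non-amenable boundedly acyclic groups of finite cohomological dimension. Their Euler characteristic can be any sufficiently large integer.

More generally, every group of type~$\F$ embeds into a boundedly acyclic group of type~$\F$.

Finally, every finitely presented group is the quotient of the fundamental group of a finite aspherical $2$-complex by a boundedly acyclic normal subgroup. Thus finite aspherical $2$-complexes realise the bounded cohomology of all finitely presented groups.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
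\section{Introduction}

Bounded cohomology governs simplicial volume~\cite{vbc}, stable commutator length~\cite{calegari} and many rigidity phenomena~\cite{monod}. Ordinary group cohomology is most accessible in the presence of a finite classifying space. For bounded cohomology the opposite has been true: outside the amenable case, the complete computations in the literature concern groups of infinite cohomological dimension. We show that every bounded cohomology algebra of a finitely presented group already occurs for a finite aspherical $2$-complex.

\subsection{Boundedly acyclic groups of type~$\F$}

Throughout, $\HH^\bullet_b$ denotes bounded cohomology with trivial real coefficients.

\begin{introdefi}[Bounded acyclicity; type~$\F$]
A group $\Gamma$ is called \emph{boundedly acyclic} when $\HH^n_b(\Gamma)$ vanishes for every $n\geq 1$. It is \emph{of type~$\F$} when it is the fundamental group of a finite aspherical complex.
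\end{introdefi}

Amenable groups are boundedly acyclic~\cite{Johnson}. The non-amenable examples have appeared with increasingly strong finiteness properties. The first ones, due to Matsumoto and Morita, are uncountable~\cite{MM}, and L\"oh found countable ones~\cite{Loeh}. Fournier-Facio, L\"oh and Moraschini constructed finitely generated and finitely presented examples~\cite{FLM}. Monod proved bounded acyclicity of Thompson's group~$F$, which is of type~$\F_\infty$~\cite{lamplighters}. Wu, Wu, Zhao and Zhou embedded every group of type~$\F_n$ into a boundedly acyclic group of type~$\F_n$~\cite{WWZZ}.

These results, like the general criteria of~\cite{binate, CFLM}, rest on subgroups that have arbitrarily many pairwise commuting conjugates. This forces torsion or free abelian subgroups of unbounded rank, so the cohomological dimension is infinite. As far as we know, it was open whether a boundedly acyclic group of finite cohomological dimension has to be amenable. It does not, even for type~$\F$:

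\begin{introthm}[Two-dimensional boundedly acyclic groups; Corollary~\ref{cor:euler}]\label{ithm:dim2}
There is a finite aspherical $2$-complex whose fundamental group is boundedly acyclic and contains a non-abelian free group. Every sufficiently large integer is the Euler characteristic of such a complex.
\end{introthm}

The dimension is optimal, since non-abelian free groups have non-zero second bounded cohomology~\cite{Brooks}.

Infinite amenable groups have vanishing $L^2$-Betti numbers~\cite{CG}. In contrast, the examples with positive Euler characteristic have positive second $L^2$-Betti number. Gromov asked whether a closed aspherical manifold with zero simplicial volume has zero Euler characteristic (see~\cite{LMR}). Our complexes are not manifolds, but they show that for finite aspherical complexes even the vanishing of all bounded cohomology does not force the Euler characteristic to vanish.

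Baumslag, Dyer and Heller embedded every group of type~$\F$ into an acyclic group of type~$\F$~\cite{BDH}. We prove the bounded counterpart:

\begin{introthm}[Embedding into boundedly acyclic groups; Corollary~\ref{cor:embed}]\label{ithm:embed}
Let $G$ be a finitely generated group with classifying space~$BG$. By attaching finitely many cells of dimension at most~$2$ to~$BG$, one can obtain an aspherical complex whose fundamental group is boundedly acyclic and contains~$G$.

In particular, every group of type~$\F$ embeds into a boundedly acyclic group of type~$\F$.
\end{introthm}

\subsection{Realisation and non-computability}

Fournier-Facio, L\"oh and Moraschini asked for a description of the semi-normed spaces that arise as the bounded cohomology of finitely presented groups~\cite[Question~10]{FLM}. The answer does not change if one insists on a finite classifying space of dimension two:

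\begin{introthm}[Realisation in dimension two; Corollary~\ref{cor:realise}]\label{ithm:realise}
For every finitely presented group~$Q$ there are a finite aspherical $2$-complex~$B$ and an epimorphism $\pi_1(B)\to Q$ that induces an isometric isomorphism of graded algebras
\[ \HH^\bullet_b(Q)\cong \HH^\bullet_b\bigl(\pi_1(B)\bigr). \]
The complex $B$ can be computed from a finite presentation of~$Q$.
\end{introthm}

The known computations and undecidability results therefore transfer to dimension two. For instance:

\begin{introcor}[Corollary~\ref{cor:examples}]
There is a finite aspherical $2$-complex whose fundamental group has bounded cohomology~$\R[x]$, with $x$ of degree~$2$. Moreover, bounded acyclicity is undecidable among groups given by finite aspherical presentations.
\end{introcor}

\subsection{The construction}

All of these results are special cases of a version of the Rips construction~\cite{Rips} with boundedly acyclic kernel (Theorem~\ref{thm:rips}). Its core is one finite $2$-complex~$K$, together with a map from the wedge of two circles to~$K$. This map is zero on bounded cohomology in positive degrees, and gluing $K$ along it to any aspherical complex, in any way, preserves asphericity (Theorem~\ref{thm:block}). The main steps are:
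\begin{itemize}
\item Map finite covers of the wedge of two circles at random to large complete graphs. At small scales these maps forget the generators, and this kills bounded classes. At large scales they satisfy a small cancellation condition, and this preserves asphericity.
\item Replace the resulting infinite complex by a finite one, using a relative form of Sapir's aspherical Higman embedding theorem~\cite{Sapir}.
\item Close up the construction with an ascending HNN-extension.
\end{itemize}
The last step follows~\cite{FLM}, with $K$ in place of mitotic groups. Random small cancellation labellings of graphs go back to Gromov~\cite{Gromov03}. The vanishing in the first step is reduced to a theorem of Bucher and Monod on automorphism groups of trees~\cite{BM}. In degree~$2$ it is related to the way random words bound efficient surfaces~\cite{CW}.

Our method leaves the following open:

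\begin{introquest}
Is there a closed aspherical manifold whose fundamental group is non-amenable and boundedly acyclic?
\end{introquest}

\subsection*{Organisation of this article}

Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:criterion} gives a criterion for bounded acyclicity. Section~\ref{sec:ua} develops the tools that control asphericity. The complex~$K$ is built in Section~\ref{sec:block}, and the Rips construction is carried out in Section~\ref{sec:rips}. The statements above are deduced in Section~\ref{sec:appl}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic definitions}\label{sec:prelim}

\subsection{Bounded cohomology}

For a discrete group~$\Gamma$, the space $\HH^\bullet_b(\Gamma)$ is the cohomology of the \emph{homogeneous complex} $\ell^\infty(\Gamma^{\bullet+1})^\Gamma$ with the simplicial coboundary. It carries the semi-norm induced by the supremum norm. The homogeneous complex is isometrically isomorphic to the \emph{bar complex} $\ell^\infty(\Gamma^\bullet)$, whose coboundary is
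\begin{align*}
\delta c(g_1,\dots,g_{n+1}) = {}& c(g_2,\dots,g_{n+1})
 +\sum_{i=1}^n(-1)^i c(g_1,\dots,g_ig_{i+1},\dots,g_{n+1})\\
 &+(-1)^{n+1}c(g_1,\dots,g_n).
\end{align*}

An \emph{ascending HNN-extension} of a group~$H$ is a group of the form $\langle H,t\mid t^{-1}ht=\varphi(h),\ h\in H\rangle$, where $\varphi$ is an injective endomorphism of~$H$.

\begin{thm}[Monod--Popa {\cite[Propositions~2 and~3]{MP}}]\label{thm:MP}
If $N$ is an ascending HNN-extension of~$H$, then the restriction $\HH^\bullet_b(N)\to\HH^\bullet_b(H)$ is injective.
\end{thm}

\begin{thm}[Moraschini--Raptis \cite{MR}]\label{thm:MR}
An epimorphism $\Gamma\to Q$ with boundedly acyclic kernel induces an isomorphism $\HH^\bullet_b(Q)\to\HH^\bullet_b(\Gamma)$.
\end{thm}

We write $F_2$ for the free group on $a$ and~$b$. Let $\TT$ be its Cayley tree, with vertex set~$F_2$, and let $\Aut(\TT)$ be the group of all automorphisms of the unlabelled tree.

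\begin{thm}[Bucher--Monod \cite{BM}]\label{thm:BM}
Let $n\geq1$. Every bounded $\Aut(\TT)$-invariant cocycle $F_2^{n+1}\to\R$ is the coboundary of a bounded $\Aut(\TT)$-invariant function $F_2^n\to\R$.
\end{thm}

This is the vanishing of the real continuous bounded cohomology of $\Aut(\TT)$. Since vertex stabilisers are compact, this cohomology is computed by invariant bounded functions on tuples of vertices~\cite[Chapter~7]{monod}.

\subsection{Aspherical complexes}

Complexes are CW-complexes, and maps between them are cellular. A \emph{graph} is a complex of dimension at most~$1$. A complex is \emph{aspherical} if it is connected and has contractible universal cover. A presentation is aspherical if its presentation complex is. The wedge of two circles labelled $a$ and~$b$ is denoted by~$R$.

Given maps $Z\leftarrow A\to B$, we write $Z\cup_A B$ for the double mapping cylinder. If $A$ is a subcomplex of $Z$ and of~$B$, this is homotopy equivalent to the ordinary union.

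\begin{lemma}[Gluing lemma \cite{SW}]\label{lem:gluing}
If $Z$, $A$, $B$ are aspherical and both maps are $\pi_1$-injective, then $Z\cup_AB$ is aspherical and the inclusions of $Z$ and~$B$ are $\pi_1$-injective. The corresponding statement holds for HNN-extensions.
\end{lemma}

\subsection{Embedding theorems}

\begin{thm}[Sapir \cite{Sapir}]\label{thm:Sapir}
A finitely generated group with an aspherical recursive presentation embeds into a group with a finite aspherical presentation.
\end{thm}

It suffices here that the relators $r_1,r_2,\dots$ can be listed by an algorithm. Indeed, after adding a generator~$z$, the relators $z, r_1z, r_2z^2,\dots$ form a decidable set and define a homotopy equivalent complex.

We call a $2$-complex \emph{enumerable} if an algorithm lists its vertices, its edges with their endpoints, and its $2$-cells with their attaching edge paths.

\begin{cor}\label{cor:Sapir}
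Every enumerable aspherical $2$-complex~$A$ admits a $\pi_1$-injective map to a finite aspherical $2$-complex.
\end{cor}

\begin{proof}
Up to homotopy, identifying all vertices of~$A$ amounts to taking a wedge with circles. So $\pi_1(A)$ embeds into a group~$H$ with an enumerable aspherical presentation on generators $h_0,h_1,\dots$. In the manner of~\cite{HNN}, we add generators $a,b,s$ and the relations
\[ s^{-1}(b^{-n}ab^n)s=h_n\, b^{-n}ab^n .\]
The elements $b^{-n}ab^n$ form a free basis of a subgroup of $H*F_2$. So do the elements $h_nb^{-n}ab^n$, as one sees by projecting to~$F_2$. By Lemma~\ref{lem:gluing}, the new presentation is aspherical and its group contains~$H$. Eliminating each $h_n$ by means of its new relation does not change the homotopy type. Theorem~\ref{thm:Sapir} applies to the resulting presentation on $a,b,s$. The embedding of~$\pi_1(A)$ is induced by a map because the target is aspherical.
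\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A criterion for bounded acyclicity}\label{sec:criterion}

A homomorphism is \emph{boundedly trivial} if it induces the zero map on~$\HH^n_b$ for every $n\geq1$.

\begin{prop}\label{prop:criterion}
Let $\psi\colon F_2\to N$ be a boundedly trivial homomorphism. If $N$ is an ascending HNN-extension of~$\psi(F_2)$, then $N$ is boundedly acyclic.
\end{prop}

We have to know that no bounded class is lost when passing from $\psi(F_2)$ to~$F_2$. This left-exactness was established by Bouarich in degree~$2$ and for certain classes of groups~\cite{Bouarich95,Bouarich01}; see also \cite[Section~3.2]{FLM} and~\cite{Sun}. These results do not cover our groups, so we give a direct argument. Its first step is a known convex version of Ellis' lemma on idempotents (compare~\cite{Marrakchi}).

\begin{lemma}\label{lem:epi}
For every epimorphism $\pi\colon E\to H$, the induced map $\pi^*\colon\HH^\bullet_b(H)\to\HH^\bullet_b(E)$ is injective and isometric.
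\end{lemma}

\begin{proof}
Let $\mathcal M$ be the weak-$*$ compact convex set of means on $\ell^\infty(E)$. We identify elements of~$E$ with Dirac means. The product
\[ (\mu\nu)(f):=\mu\bigl(x\mapsto\nu(y\mapsto f(xy))\bigr) \]
is associative, and $\mu\mapsto\mu\nu$ is continuous and affine for each~$\nu$. The means that give full mass to~$\ker\pi$ form a closed convex subsemigroup~$\mathcal S$, which is invariant under conjugation by~$E$.

By compactness, there is a minimal non-empty closed convex set $\mathcal L\subset\mathcal S$ with $\mathcal S\mathcal L\subset\mathcal L$. For $\nu\in\mathcal L$, the set $\{\mu\in\mathcal L\mid\mu\nu=\mu\}$ is non-empty by the Markov--Kakutani theorem. It is closed, convex and stable under left multiplication by~$\mathcal S$, so it equals~$\mathcal L$. Fix $e\in\mathcal L$. Taking $\nu=\sigma e$, we get
\[ e\sigma e=e\qquad\text{for all }\sigma\in\mathcal S. \]
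In particular, $ee=e$. For $x\in E$, the conjugate $e_x:=xex^{-1}$ has the same property. Hence, for all $\sigma\in\mathcal S$,
\[ e\sigma e_x=(ee_xe)\sigma e_x=e\,(e_x\,e\sigma\, e_x)=ee_x .\]
Set $s(x):=exe=ee_xx$. Then
\[ s(x)s(y)=exeye=e\,e_x\,e_{xy}\,xy=e\,e_{xy}\,xy=s(xy). \]
Moreover, $s(y)=e$ for $y\in\ker\pi$, and then $s(xy)=s(x)$. So $s$ descends to a multiplicative map $s\colon H\to\mathcal M$, and $s(h)$ gives full mass to~$\pi^{-1}(h)$.

For $c\in\ell^\infty(E^n)$ we define
\[ (\tau c)(h_1,\dots,h_n):=\int\cdots\int c(x_1,\dots,x_n)\;ds(h_n)(x_n)\cdots ds(h_1)(x_1), \]
where $x_n$ is integrated first and $x_1$ last. This order agrees with the definition of the product. Thus integrating a function of $x_ix_{i+1}$ over $x_{i+1}$ and then over~$x_i$ amounts to integrating it against $s(h_i)s(h_{i+1})=s(h_ih_{i+1})$. It follows that $\tau$ is a cochain map between the bar complexes. It has norm at most~$1$ and is a left inverse of~$\pi^*$. Since $\pi^*$ also has norm at most~$1$, the lemma follows.
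\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
In the composition
\[ \HH^n_b(N)\to\HH^n_b\bigl(\psi(F_2)\bigr)\to\HH^n_b(F_2) \]
both maps are injective (Theorem~\ref{thm:MP} and Lemma~\ref{lem:epi}). For $n\geq1$ the composition is zero.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Universally aspherical maps}\label{sec:ua}

We will glue complexes along maps that are far from $\pi_1$-injective, so Lemma~\ref{lem:gluing} is not enough. The following notion, which is close in spirit to aspherical relative presentations~\cite{BP}, takes its place.

\begin{defi}[Universally aspherical maps]
Let $A$ be a non-empty complex and let $B$ be a connected complex. A map $A\to B$ is \emph{universally aspherical} if for every map from $A$ to an aspherical complex~$Z$, the complex $Z\cup_AB$ is aspherical and $Z\to Z\cup_AB$ is $\pi_1$-injective.
\end{defi}

This depends only on the homotopy class of the map, and homotopy equivalences of connected complexes are universally aspherical.

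\begin{lemma}\label{lem:ua}
\hfil
\begin{enumerate}
\item Compositions of universally aspherical maps are universally aspherical.
\item If $A\to B$ is universally aspherical and $A\to C$ is any map to a connected complex, then $C\to C\cup_AB$ is universally aspherical. In particular, so is $C\to C\vee B$ for aspherical~$B$.
\item If $P_0\subset P_1\subset\cdots$ are universally aspherical inclusions, then so is $P_0\subset\bigcup_kP_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Ad~1.} For maps $A\to B\to C$ we have $Z\cup_AC\simeq(Z\cup_AB)\cup_BC$, relative to~$Z$.

\emph{Ad~2.} We have $Z\cup_C(C\cup_AB)\simeq Z\cup_AB$, relative to~$Z$. The inclusion of a point into an aspherical complex is universally aspherical by Lemma~\ref{lem:gluing}.

\emph{Ad~3.} Spheres and discs are compact, so this follows from the first part.
\end{proof}

\subsection{Small cancellation}

An \emph{immersion} of graphs $p\colon X\to Y$ is a locally injective map that sends open edges homeomorphically onto open edges. A \emph{cycle} in~$X$ is a cyclically reduced closed edge path of positive length. A \emph{piece} is a reduced edge path~$\gamma$ in~$X$ of positive length for which there is an edge path $\gamma'\neq\gamma$ in~$X$ with $p\gamma'=p\gamma$. The immersion \emph{satisfies~$C(6)$} if no cycle is a concatenation of at most five pieces.

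\begin{prop}\label{prop:C6}
Every $C(6)$ immersion $p\colon X\to Y$ from a non-empty graph to a connected graph is universally aspherical.
\end{prop}

When $Z$ is a point, this is the asphericity of graphical small cancellation presentations~\cite{Gromov03,Ollivier,Gruber}. We adapt the usual Euler characteristic argument to arbitrary~$Z$.

\begin{proof}
Let $X\to Z$ be a map to an aspherical complex and let $W:=Z\cup_XY$. We identify $X$ with $X\times\{1/2\}\subset W$. It cuts $W$ into two mapping cylinders $Z'\simeq Z$ and $Y'\simeq Y$ with $Z'\cap Y'=X$. Let $S$ be a $2$-sphere or a disc, and let $f\colon(S,\partial S)\to(W,Z)$ be continuous. We claim:
\begin{itemize}
\item[$(*)$] If $S$ is a sphere, then $f$ is null-homotopic. If $S$ is a disc, then $f|_{\partial S}$ is null-homotopic in~$Z$.
\end{itemize}

After a homotopy relative to~$\partial S$, there is a compact subsurface~$\Sigma$ in the interior of~$S$ such that
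\[ f(\Sigma)\subset Y'\quad\text{and}\quad f(\overline{S\setminus\Sigma})\subset Z'. \]
To see this, give $Z$ height~$0$ and $Y$ height~$1$. Choose $\Sigma$ to contain all points mapped to height $\geq2/3$ and no point mapped to height $\leq1/3$, and then shrink $[1/3,2/3]$ to its midpoint. Note that $f(\partial\Sigma)\subset X$.

We give a component of~$\Sigma$ with $m$ boundary circles the weight~$3^m$, and prove~$(*)$ by induction on the total weight. If $\Sigma$ is empty or is the whole sphere, then $(*)$ holds because $Z'$ and $Y'$ are aspherical. Otherwise, there are two cases.

\emph{Case~1: Some circle of~$\partial\Sigma$ is null-homotopic in~$X$.} We cut $S$ along this circle and cap off both sides with the same null-homotopy. The cap adjacent to~$\Sigma$ is added to~$\Sigma$. This gives a map from a sphere and a map from a copy of~$S$, both of smaller total weight. They satisfy~$(*)$ by induction, and hence so does~$f$.

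\emph{Case~2: All circles of~$\partial\Sigma$ are essential in~$X$.} After a homotopy near~$\partial\Sigma$, they are mapped to cycles. Let $\Sigma_0$ be a component of~$\Sigma$, with $m\geq1$ boundary circles. The composition of $f|_{\Sigma_0}$ with the retraction $Y'\to Y$ is homotopic, relative to the boundary, to a map~$g$ that is transverse to the midpoints of the edges of~$Y$. Consider the arcs among the components of the preimage of these midpoints. Every edge of a boundary cycle contains exactly one endpoint of an arc.

No arc cuts a disc off~$\Sigma_0$, because a non-constant immersed path in a graph is never a null-homotopic loop. In particular, $m\geq2$. Since $\Sigma_0$ is planar, the arcs fall into at most $\max\{1,3m-6\}<3m$ classes of parallel arcs. Each class spans a rectangle, which we call a \emph{band}; it is degenerate if the class has only one arc. A band meets~$\partial\Sigma_0$ in two intervals. Extended by half-edges, these give two edge paths in~$X$, the \emph{ends} of the band. As $g$ is constant on the arcs, the two ends, suitably oriented, have the same image in~$Y$.

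Each boundary cycle is a cyclic concatenation of ends, and there are fewer than $6m$ ends. So some boundary cycle consists of at most five ends. By~$C(6)$, one of them is not a piece. The two ends of its band are then the same path in~$X$. For an outermost arc~$\alpha$ of this band, $f\circ\alpha$ is therefore a loop. This loop is null-homotopic in~$Y'$, since $g\circ\alpha$ is constant.

We can thus homotope $f|_{\Sigma_0}$ within~$Y'$, relative to the boundary, so that a thin strip around~$\alpha$ is mapped into~$X$. We remove the strip from~$\Sigma$. If $\alpha$ joins two boundary circles, then $\Sigma_0$ becomes a surface with $m-1$ boundary circles. Otherwise, it splits into two surfaces with $m+1$ boundary circles in total. Neither is a disc, so each has at most $m-1$ of them. As $2\cdot3^{m-1}<3^m$, the total weight drops. This proves~$(*)$.

By~$(*)$, we have $\pi_2(W)=0$ and $Z\to W$ is $\pi_1$-injective. So the preimage of~$Z$ in the universal cover~$\widetilde W$ has contractible components. All other cells of~$\widetilde W$ have dimension at most~$2$, whence $\HH_n(\widetilde W;\Z)=0$ for $n\geq3$. By the theorems of Hurewicz and Whitehead, $\widetilde W$ is contractible.
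\end{proof}

\subsection{A relative version of Sapir's theorem}

Theorem~\ref{thm:Sapir} does not tell us what happens to the embedding when relations are later imposed on the subgroup. We obtain this control by applying the theorem to three parts of the complex separately.

\begin{prop}\label{prop:finite}
Every connected enumerable simplicial complex~$P$ of dimension~$2$ admits a universally aspherical map to a finite $2$-complex.
\end{prop}

\begin{proof}
By attaching a new triangle along each edge, we may assume that every simplex of~$P$ lies in a triangle.

\emph{Step~1: Three parts.} Map the barycentric subdivision of~$P$ simplicially to the standard triangle, sending the barycentres of the $i$-simplices to the $i$-th vertex. For $i\in\{0,1,2\}$, let $U_i\subset P$ be the set of points at which the $i$-th barycentric coordinate of this map is maximal. Put
\[ U_{ij}:=U_i\cap U_j\quad(i\neq j),\qquad V:=U_0\cap U_1\cap U_2. \]
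These are subcomplexes of the second barycentric subdivision, and the $U_i$ cover~$P$. The components of~$U_i$ are cones, those of~$U_{ij}$ are star-shaped trees, and $V$ is discrete. Each of these components meets~$V$.

Let $CV$ be the cone over~$V$. For a complex~$A$ containing~$V$, we write $\overline A:=A\cup CV$, where $A\cap CV=V$.

Let $A$ be one of the $U_i$ or~$U_{ij}$. Collapsing each component of~$A$ to a point is a homotopy equivalence from~$\overline A$ to a connected graph with edge set~$V$. So $\overline A$ is aspherical. Moreover, for \emph{every} connected complex $Z\supset P$,
\begin{equation}\label{eq:inj}
\overline A\to\overline Z\quad\text{is $\pi_1$-injective.}
\end{equation}
Indeed, $\overline Z/Z$ is a graph with two vertices and edge set~$V$. The induced map between the two graphs is bijective on edges. Thus it is an immersion, and hence $\pi_1$-injective. In particular, $\overline U_{ij}\to\overline U_i$ is $\pi_1$-injective.

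\emph{Step~2: The finite complex.} Enumerate the edges of the graph~$\overline U_{ij}$ and map the $n$-th edge to the loop $b^{-n}ab^n$ in~$R$. This map is $\pi_1$-injective. Let $M_{ij}=M_{ji}$ be its mapping cylinder, attached to~$\overline P$ along~$\overline U_{ij}$. For $\{i,j,k\}=\{0,1,2\}$, set
\[ \widehat U_i:=\overline U_i\cup M_{ij}\cup M_{ik}. \]
This is an enumerable $2$-complex. By Lemma~\ref{lem:gluing}, it is aspherical and $\overline U_i\to\widehat U_i$ is $\pi_1$-injective. Corollary~\ref{cor:Sapir} provides a $\pi_1$-injective map from~$\widehat U_i$ to a finite aspherical $2$-complex. Let $K_i$ be its mapping cylinder, attached along~$\widehat U_i$, and put
\[ K':=K_0\cup K_1\cup K_2\supset P. \]
The intersection $K_0\cap K_1=M_{01}$ is homotopy equivalent to~$R$. The intersection $(K_0\cup K_1)\cap K_2=M_{02}\cup M_{12}$ is homotopy equivalent to $R\vee R$, because $M_{02}\cap M_{12}=CV$ is contractible. So, up to homotopy, $K'$ is obtained from three finite $2$-complexes by forming two double mapping cylinders over finite graphs. Hence $K'$ is homotopy equivalent to a finite $2$-complex.

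\emph{Step~3: The inclusion $P\subset K'$ is universally aspherical.} Let $P\to Z$ be a map to an aspherical complex. After passing to the mapping cylinder, we may assume that $P\subset Z$. We build $Z\cup K'$ in stages.

First, $\overline Z$ is homotopy equivalent to the wedge of~$Z$ with circles. So it is aspherical, and $Z\to\overline Z$ is $\pi_1$-injective.

Next, let $\widehat Z:=\overline Z\cup M_{01}\cup M_{02}\cup M_{12}$. For each~$i$, this complex arises from~$\overline Z$ by gluing $\widehat U_i$ along~$\overline U_i$ and then $M_{jk}$ along~$\overline U_{jk}$. By~\eqref{eq:inj} and Lemma~\ref{lem:gluing}, it is aspherical, and the inclusions of $\overline Z$ and of all three~$\widehat U_i$ are $\pi_1$-injective.

Finally, $Z\cup K'$ arises from~$\widehat Z$ by gluing each $K_i$ along~$\widehat U_i$. Three more applications of Lemma~\ref{lem:gluing} complete the proof.
\end{proof}

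%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Killing the bounded cohomology of the free group}\label{sec:block}

The goal of this section is the following building block.

\begin{thm}\label{thm:block}
There are a finite aspherical $2$-complex~$K$ and a universally aspherical map $R\to K$ such that the induced homomorphism $F_2\to\pi_1(K)$ is boundedly trivial.
\end{thm}

\subsection{Random immersions}

Let $D_k\subset F_2$ be the ball of radius~$k$ around~$1$. The vertex set $V(X)$ of a covering $X\to R$ is a right $F_2$-set: $ug$ is the endpoint of the lift of~$g$ that starts at~$u$. Coverings need not be connected.

\begin{lemma}\label{lem:random}
For every $k\geq1$ there are a finite covering $X_k\to R$, a finite complete graph~$Y_k$ and a $C(6)$ immersion $p_k\colon X_k\to Y_k$ with the following properties:
\begin{enumerate}
\item For each $u\in V(X_k)$, the map $\psi_u\colon D_k\to V(Y_k)$, $g\mapsto p_k(ug)$ is injective.
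\item For uniformly distributed $u\in V(X_k)$, the distribution of~$\psi_u$ has $\ell^1$-distance at most~$1/k$ from the uniform distribution on all injections $D_k\to V(Y_k)$.
\end{enumerate}
Such data can be computed from~$k$.
\end{lemma}

\begin{proof}
Let $d:=|D_k|$ and $s:=2d+3$. As $F_2$ is residually finite, $R$ has a finite connected covering~$X^0$ in which all cycles have length greater than~$5s$. The graph~$X^0$ has no loops or multiple edges. Since $2k<5s$, the map $g\mapsto vg$ is injective on~$D_k$ for each vertex~$v$ of~$X^0$.

We keep $X^0$ fixed and let $n$ be large. Let $Y$ be the complete graph on $n$ vertices, and let $X$ be the disjoint union of $n^{d+1}$ copies of~$X^0$. For each copy, we choose an injection $V(X^0)\to V(Y)$, uniformly at random and independently. These injections extend to embeddings of graphs, which together form an immersion $p\colon X\to Y$. The first property holds by construction.

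The probability that the images of two given copies share at least $s$ vertices is $O(n^{-s})$. So the probability that this happens for some pair of copies is $O(n^{2d+2-s})=O(n^{-1})$. Suppose that it does not happen. Since each copy is embedded, two distinct paths with the same image lie in different copies. A reduced path of length~$s$ in~$X^0$ visits $s+1$ distinct vertices. Therefore all pieces are shorter than~$s$, and $p$ satisfies~$C(6)$.

Let $I$ be the set of injections $D_k\to V(Y)$, so that $|I|\leq n^d$. Fix $v\in V(X^0)$. As $u$ runs through the copies of~$v$, the maps $\psi_u$ are $n^{d+1}$ independent uniform samples from~$I$. The relative frequency of a given element of~$I$ has mean $|I|^{-1}$ and variance at most $(|I|\,n^{d+1})^{-1}$. Hence the expected $\ell^1$-distance between the empirical and the uniform distribution is at most
\[ |I|\cdot\bigl(|I|\,n^{d+1}\bigr)^{-1/2}\leq n^{-1/2}. \]
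By the triangle inequality, the same bound holds after averaging over~$v$. By Markov's inequality, the second property fails with probability at most~$kn^{-1/2}$.

For large~$n$, some choice therefore meets all requirements. The lower bound on the length of cycles, the upper bound on the number of shared vertices and the second property are finite conditions. So an exhaustive search finds suitable data.
\end{proof}

\begin{construction}\label{constr:P}
Let $P_0:=R$ and $P_k:=P_{k-1}\cup_{X_k}Y_k$. Here $X_k$ is mapped to $R\subset P_{k-1}$ by the covering map and to~$Y_k$ by~$p_k$. The union $P:=\bigcup_kP_k$ is a connected enumerable square complex. The inclusion $R\subset P$ is universally aspherical by Proposition~\ref{prop:C6} and Lemma~\ref{lem:ua}.
\end{construction}

\subsection{Averaging bounded cocycles}

\begin{prop}\label{prop:trivial}
The homomorphism $\iota\colon F_2\to\Pi:=\pi_1(P)$ induced by $R\subset P$ is boundedly trivial.
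\end{prop}

\begin{proof}
We fix a maximal tree in~$P$. Then every edge path in~$P$ defines an element of~$\Pi$, and concatenation corresponds to multiplication. Let $n\geq1$ and let $c\in\ell^\infty(\Pi^{n+1})^\Pi$ be a cocycle.

Let $k\geq1$. For $u\in V(X_k)$, let $\tau_u\in\Pi$ be given by the edge $\{u\}\times[0,1]$, which runs from the vertex of~$R$ to~$p_k(u)$. Define
\[ \theta_u\colon F_2\to\Pi,\qquad \theta_u(g):=\iota(g)\,\tau_{ug}. \]
Writing $\mathbb E_u$ for the average over $u\in V(X_k)$, we set
\begin{align*}
c_k(g_0,\dots,g_n)&:=\mathbb E_u\; c(\theta_ug_0,\dots,\theta_ug_n),\\
\beta_k(g_0,\dots,g_{n-1})&:=\mathbb E_u\sum_{i=0}^{n-1}(-1)^i\,
 c(\iota g_0,\dots,\iota g_i,\theta_ug_i,\dots,\theta_ug_{n-1}).
\end{align*}
Both functions are $F_2$-invariant, because $\theta_u(hg)=\iota(h)\,\theta_{uh}(g)$ and $u\mapsto uh$ permutes~$V(X_k)$. The usual prism identity and $\delta c=0$ give
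\[ \delta\beta_k=c_k-\iota^*c. \]
Moreover, $\|\beta_k\|_\infty\leq n\|c\|_\infty$ for all~$k$. Along a subsequence, the $\beta_k$ therefore converge pointwise to a bounded $F_2$-invariant function~$\beta$. The $c_k$ then converge pointwise to the bounded cocycle
\[ c_\infty:=\iota^*c+\delta\beta. \]

We claim that $c_\infty$ is $\Aut(\TT)$-invariant. Since $F_2$ acts transitively on the vertices of~$\TT$, it suffices to consider $\alpha\in\Aut(\TT)$ with $\alpha(1)=1$. Fix $g_0,\dots,g_n\in F_2$ and let $k$ be so large that they lie in~$D_k$.

Let $\psi\colon D_k\to V(Y_k)$ be an injection and let $g\in D_k$. As $Y_k$ is complete, $\psi$ sends the geodesic from $1$ to~$g$ to an edge path in~$Y_k$. Let $\ell_\psi(g)\in\Pi$ be the element defined by this path, and put
\[ \Phi(\psi):=c\bigl(\ell_\psi(g_0),\dots,\ell_\psi(g_n)\bigr). \]
The squares of $X_k\times[0,1]$ above the lift of~$g$ at~$u$ show that
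\[ \theta_u(g)=\tau_u\,\ell_{\psi_u}(g). \]
Furthermore, $\alpha$ preserves~$D_k$ and $\ell_\psi(\alpha g)=\ell_{\psi\circ\alpha}(g)$. By $\Pi$-invariance of~$c$, we obtain
\[ c_k(g_0,\dots,g_n)=\mathbb E_u\,\Phi(\psi_u),\qquad
   c_k(\alpha g_0,\dots,\alpha g_n)=\mathbb E_u\,\Phi(\psi_u\circ\alpha). \]
The uniform distribution on injections is invariant under $\psi\mapsto\psi\circ\alpha$. By Lemma~\ref{lem:random}, these two numbers thus differ by at most $2\|c\|_\infty/k$. Letting $k$ tend to infinity proves the claim.

By Theorem~\ref{thm:BM}, the cocycle~$c_\infty$ has a bounded $F_2$-invariant primitive. Hence $[\iota^*c]=[c_\infty]=0$ in $\HH^n_b(F_2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:block}}

The second barycentric subdivision of~$P$ is an enumerable simplicial complex. Proposition~\ref{prop:finite} thus gives a universally aspherical map from~$P$ to a finite $2$-complex~$K$. The composition $R\to P\to K$ is universally aspherical (Construction~\ref{constr:P} and Lemma~\ref{lem:ua}). On fundamental groups it is boundedly trivial (Proposition~\ref{prop:trivial}). Finally, $K\simeq R\cup_RK$ is aspherical, because $R$ is. \qed

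%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Rips construction with boundedly acyclic kernel}\label{sec:rips}

We can now prove the main result.

\begin{thm}\label{thm:rips}
Let $G$ be a finitely generated group with classifying space~$BG$, let $Q$ be a finitely presented group, and let $\rho\colon G\to Q$ be a homomorphism. Then there is an aspherical complex $B\supset BG$, with fundamental group~$\Gamma$, such that:
\begin{enumerate}
\item The complex $B$ is obtained from~$BG$ by attaching finitely many cells of dimension at most~$2$.
\item The inclusion $BG\subset B$ induces an embedding $G\to\Gamma$.
\item The homomorphism $\rho$ extends to an epimorphism $\Gamma\to Q$ whose kernel is $3$-generated and boundedly acyclic.
\end{enumerate}
\end{thm}

We fix a finite presentation $Q=\langle S\mid\mathcal R\rangle$ with reduced relators, where $a,b\notin S$. Let $R_S$ be the wedge of circles labelled by~$S$, and let $F(S):=\pi_1(R_S)$.

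\subsection{The complex}

We need a graphical version of the small cancellation words used by Rips~\cite{Rips}.

\begin{lemma}\label{lem:words}
Let $d\geq1$ and let $w_1,\dots,w_d\in F_2*F(S)$ be reduced words, each of which is empty or begins and ends with a letter of~$S^{\pm1}$. Then there are a finite connected graph~$X$, a basis $x_1,\dots,x_d$ of~$\pi_1(X)$ and a $C(6)$ immersion $p\colon X\to R\vee R_S$ such that
\[ p_*(x_i)\in F_2\cdot w_i\cdot F_2\qquad\text{for all }i. \]
\end{lemma}

\begin{proof}
Let $n:=\max\{6,d\}$. Start with a path with vertices $v_1,\dots,v_d$, labelled~$b^{d-1}$. At~$v_i$, attach a circle labelled
\[ a\,w_i\,a\,b^{in+1}\,a\,b^{in+2}\,a\cdots a\,b^{in+n}\,a. \]
The labels define an immersion~$p$. The circles, joined to~$v_1$ along the path, give a basis of the required form.

We call the displayed segments~$b^e$ with $e>n$ \emph{blocks}. Their lengths are pairwise distinct, all other maximal $b$-segments of~$X$ are shorter, and $a$-edges meet a block only at its endpoints. So there is only one path labelled $ab^ea$ for each such~$e$. As $p$ is an immersion, no piece contains this path or its inverse. Every cycle runs through an entire circle, hence through $n\geq6$ pairwise disjoint blocks. If the cycle is cut at no more than five vertices, then one of these blocks contains no cut point. The part containing it also contains both adjacent $a$-edges, so it is not a piece.
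\end{proof}

\begin{construction}\label{constr:B}
Let $R\to K$ be as in Theorem~\ref{thm:block}, with the image of the vertex of~$R$ as base point, and let $\Lambda:=\pi_1(K)$. We set
\[ L:=K\vee R_S\vee BG,\qquad\text{so that}\qquad\pi_1(L)=\Lambda*F(S)*G. \]
The complex $L$ is aspherical. The evident map $j\colon R\vee R_S\to L$ is universally aspherical by Lemma~\ref{lem:ua}.

Let $(g_i,w_i)_{1\leq i\leq d}$ be the following list of pairs, where $g_i\in\pi_1(L)$ and $w_i\in F_2*F(S)$:
\begin{itemize}
\item[(R1)] $(\lambda,1)$, for $\lambda$ in a finite generating set of~$\Lambda$;
\item[(R2)] $(g,w_g)$, for $g$ in a finite generating set of~$G$, where $w_g\in F(S)$ represents~$\rho(g)$;
\item[(R3)] $(q,q)$, for $q\in S$;
\item[(R4)] $(1,qaq^{-1})$ and $(1,qbq^{-1})$, for $q\in S^{\pm1}$;
\item[(R5)] $(1,r)$, for $r\in\mathcal R$;
\item[(R6)] any finite number of copies of $(1,1)$.
\end{itemize}
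The pairs in (R6) only serve to adjust the Euler characteristic.

Let $p\colon X\to R\vee R_S$ and $x_1,\dots,x_d$ be given by Lemma~\ref{lem:words}, and let $f\colon X\to L$ be a based map with $f_*(x_i)=g_i$. We define $B$ by attaching $X\times[0,1]$ to~$L$, using $f$ on $X\times\{0\}$ and $j\circ p$ on $X\times\{1\}$. Thus
\begin{equation}\label{eq:Gamma}
\Gamma=\pi_1(B)=\bigl\langle\, \Lambda*F(S)*G,\ t\ \bigm|\ t^{-1}g_it=j_*p_*(x_i),\ 1\leq i\leq d\,\bigr\rangle.
\end{equation}
\end{construction}

\subsection{Proof of Theorem~\ref{thm:rips}}

We first show that $B$ is aspherical. Let $\varepsilon\colon\Gamma\to\Z$ send $t$ to~$1$ and $\pi_1(L)$ to~$0$. The corresponding cover~$C$ of~$B$ consists of copies $L_n$ of~$L$, for $n\in\Z$, and of cylinders $X\times[n,n+1]$. Such a cylinder is attached to~$L_n$ by~$f$ and to~$L_{n+1}$ by~$j\circ p$. For $m\leq n$, let $C_{m,n}$ be the union of $L_m,\dots,L_n$ and the cylinders between them. Then
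\[ C_{m,m}=L_m\qquad\text{and}\qquad C_{m,n+1}=C_{m,n}\cup_XL_{n+1}. \]
The map $j\circ p$ is universally aspherical (Proposition~\ref{prop:C6} and Lemma~\ref{lem:ua}). By induction on~$n$, each $C_{m,n}$ is aspherical and each inclusion $C_{m,n}\subset C_{m,n+1}$ is $\pi_1$-injective. Every compact subset of~$C$ lies in some~$C_{m,n}$. Hence $C$ is aspherical, and so is~$B$.

\emph{Ad~1.} The complex $K$ is a finite $2$-complex, and $R_S$ and $X$ are finite graphs.

\emph{Ad~2.} Let $m\leq0\leq n$. The image of $j\circ p$ lies in $K\vee R_S$, so the copy of~$BG$ in~$L_0$ is a wedge summand of~$C_{m,0}$. Therefore $G$ embeds into $\pi_1(C_{m,0})$, and thus into $\pi_1(C_{m,n})$. By compactness, $G$ embeds into $\pi_1(C)\leq\Gamma$.

\emph{Ad~3.} Let $\psi\colon F_2\to\Lambda\to\Gamma$ be the natural homomorphism, and set
\[ H:=\psi(F_2),\qquad N:=\langle H,t\rangle. \]
The group $N$ is $3$-generated. In~$\Gamma$, the relations~\eqref{eq:Gamma} give
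\[ t^{-1}g_it\in H\,w_i\,H\qquad\text{for all }i. \]

By (R1), the image of~$\Lambda$ lies in $tHt^{-1}\subset N$. This has two consequences. First, $\psi\colon F_2\to N$ factors through $F_2\to\Lambda$ and hence is boundedly trivial. Second, $t^{-1}Ht\subset H$, so $N$ is a quotient of an ascending HNN-extension of~$H$. Every element of this extension has the form $t^kht^{-l}$ with $h\in H$. If it is trivial in~$N$, then $\varepsilon$ shows that $k=l$, and so $h=1$. Thus $N$ is itself an ascending HNN-extension of~$H$. By Proposition~\ref{prop:criterion}, the group $N$ is boundedly acyclic.

By (R1) and (R2), the group $\Gamma$ is generated by $N$ and~$S$. By (R4), every $q\in S$ normalises~$H$. By (R3), we have $t^{-1}qt\in HqH=Hq$, that is, $qtq^{-1}\in tH$. Hence $qNq^{-1}=N$, and $N$ is normal in~$\Gamma$.

There is an epimorphism $\Gamma\to Q$ that kills $\Lambda$ and~$t$, is the identity on~$S$, and equals $\rho$ on~$G$. Indeed, for each pair in our list, $g_i$ and $w_i$ have the same image in~$Q$. This epimorphism factors through~$\Gamma/N$. By (R5), the generators $S$ of~$\Gamma/N$ satisfy the relations~$\mathcal R$. So $\Gamma/N\to Q$ is an isomorphism. \qed

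%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vanishing, realisation and non-computability}\label{sec:appl}

We start with the case in which $Q$ is trivial, which gives Theorems~\ref{ithm:embed} and~\ref{ithm:dim2}.

\begin{cor}\label{cor:embed}
Every finitely generated group~$G$ embeds into a $3$-generated boundedly acyclic group~$\Gamma$ with a classifying space that arises from a given~$BG$ by attaching finitely many cells of dimension at most~$2$. In particular, if $G$ has a finite classifying space of dimension $n\geq2$, then $\Gamma$ can be chosen to have one as well.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:rips} with $Q=1$.
\end{proof}

\begin{cor}\label{cor:euler}
Consider the finite aspherical complexes whose fundamental groups are boundedly acyclic and contain~$F_2$.
\begin{enumerate}
\item Every sufficiently large integer is the Euler characteristic of such a complex of dimension~$2$.
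\item Every integer is the Euler characteristic of such a complex of dimension~$3$.
\end{enumerate}
\end{cor}

\begin{proof}
We use Construction~\ref{constr:B} with the empty presentation of the trivial group and with $BG$ finite. Then
\[ \chi(B)=\chi(L)-\chi(X)=\chi(K)+\chi(BG)+d-2. \]
Let $d_\Lambda$ and $d_G$ be the sizes of the chosen generating sets of $\Lambda$ and~$G$. By (R6), the number~$d$ can be any integer with $d\geq d_\Lambda+d_G$.

\emph{Ad~1.} Take $BG=R$.

\emph{Ad~2.} Take for $BG$ the product of three wedges of $m\geq2$ circles. Then $\chi(BG)+d_G=(1-m)^3+3m$, which tends to~$-\infty$ as $m$ grows.
\end{proof}

The case in which $G$ is trivial gives Theorem~\ref{ithm:realise}.

\begin{cor}\label{cor:realise}
There is an algorithm that turns a finite presentation of a group~$Q$ into a finite aspherical presentation of a group~$\Gamma$, together with an epimorphism $\Gamma\to Q$ that induces an isometric isomorphism of algebras $\HH^\bullet_b(Q)\to\HH^\bullet_b(\Gamma)$.
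\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:rips} with $BG$ a point. The induced homomorphism of algebras is bijective by Theorem~\ref{thm:MR} and isometric by Lemma~\ref{lem:epi}.

The complex~$K$ and the map $R\to K$ do not depend on~$Q$. Up to homotopy, they are described by one finite presentation and two words. Given these, Lemma~\ref{lem:words} and Construction~\ref{constr:B} are explicit. They produce the finite presentation~\eqref{eq:Gamma}, whose presentation complex is homotopy equivalent to~$B$.
\end{proof}

\begin{cor}\label{cor:examples}
\hfil
\begin{enumerate}
\item There is a group~$\Gamma$ with a finite aspherical presentation such that $\HH^\bullet_b(\Gamma)\cong\R[x]$, with $x$ of degree~$2$.
\item No algorithm decides bounded acyclicity for all groups given by finite aspherical presentations. The same holds for the vanishing of~$\HH^n_b$, for each fixed $n\geq2$.
\end{enumerate}
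\end{cor}

\begin{proof}
\emph{Ad~1.} Thompson's group~$T$ is finitely presented, and its bounded cohomology is the polynomial algebra on the bounded Euler class~\cite{binate,lamplighters}. Apply Corollary~\ref{cor:realise} to~$T$.

\emph{Ad~2.} These problems are undecidable for general finite presentations~\cite[Theorem~8.1]{FLM}. Corollary~\ref{cor:realise} reduces the general case to the aspherical one.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
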